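# Harmonic extensions and vortex states of the classical XY model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nearest neighbor XY ferromagnet on $\mathbb Z^d$ has Gibbs states which are not translation invariant, at low temperature if $d=4$ and at every temperature below the critical one if $d\ge5$. At low temperature we obtain states containing a rigid vortex sheet. This answers a question raised by Fröhlich and Pfister in 1983. We also prove translation symmetry breaking for the $O(n)$ model in dimensions $d\ge n+3$. The main tool is an infrared bound valid in every invariant Gibbs state of a layered system, obtained from conditional expectations and harmonic extensions.

## 1 Introduction

We study whether a ferromagnet with a continuous symmetry can break the translation symmetry of the lattice. For the Ising model the answer is classical. There are states with a rigid interface at low temperature when $d\ge3$ [Dob72, vB75], and all states are translation invariant when $d=2$ [Aiz80, Hig81].

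In the XY model an interface can be spread out into a slow rotation. Fröhlich and Pfister [FP83] proved that the surface tension vanishes, and deduced the absence of interfaces. Building on [MMP78], they also classified the translation invariant states at all but countably many temperatures. They raised the possibility that for $d\ge4$ translation invariance is broken by a defect of codimension two, a vortex sheet.

Shlosman and Vignaud [SV07] later proved rigidity of interfaces in certain discrete nonlinear sigma models. The recent work [GM26] gives energy estimates for the $O(n)$ model at low temperature in a fixed box, uniformly in the boundary condition. To our knowledge, no Gibbs state without translation invariance has been constructed for the nearest neighbor $O(n)$ ferromagnet with $n\ge2$, in any dimension. We construct such states here.

One step of our proof uses an idea of Shen [She13], developed for the dipole gas. Instead of decomposing a field by Fourier analysis, one conditions on its values outside a domain $U$ and writes
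$$\phi=P_U\phi+\zeta_U .$$
Here $P_U\phi$ is the harmonic extension. It becomes flat as $U$ grows, while the fluctuations $\zeta_U$ in separated domains decouple. Our spins are not Gaussian, but their fluctuations $\zeta_U$ are dominated by independent Gaussians. This replaces the flow of coupling constants in [She13].

Roughly, we force a defect through a slab of width $W$ by twisted boundary conditions. The periodic state of the slab averages over all positions of the defect. The usual infrared bound [FSS76] applies to this average, and deteriorates with $W$ when we condition on the position. The bound on $\zeta_U$ is local, and survives in each ergodic state with no loss. It keeps the defect from spreading out as $W\to\infty$. For $d=4$ we also need the lattice to pin the sheet, and a second harmonic extension, across the sheet, produces the required energy barrier.

Three other ideas are borrowed. Reflection positivity parallel to an interface was used in [SV07]. Passing from torus estimates to all invariant states is in the spirit of the forbidden gap argument of [BK06]. The inequality of Section 6 is a variant of those in [MMP78, FP83], which go back to [Gin70, Leb77].

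## 2 Outline of the paper

### 2.1 Settings and notations

On $\mathbb Z^k$ let $\nabla$ be the gradient along bonds, and let $\Delta v(z)=\sum_{z'\sim z}(v(z')-v(z))$. We write $(f,v)=\sum_zf(z)v(z)$, where $f$ is always real and finitely supported, and $v$ may be vector valued. Translations are denoted by $\tau_z$.

For finite $U\subset\mathbb Z^k$, the function $P_Uv$ is harmonic in $U$ and equals $v$ outside $U$. Let $G_U$ be the Dirichlet Green's function of $-\Delta$, extended by zero. Then
$$v-P_Uv=G_U(-\Delta v),\qquad (f,G_Uf)=\|\nabla G_Uf\|^2=\sup_{\operatorname{supp}v\subset U}\big\{2(f,v)-\|\nabla v\|^2\big\}.\tag{2.1}$$
If $k\ge3$, the last quantity increases to $(f,Gf)$ as $U\uparrow\mathbb Z^k$, where $G$ is the Green's function of $\mathbb Z^k$. Let $f_\ell$ be the uniform probability on $\{1,\dots,\ell\}^k$. Since $G$ vanishes at infinity, $(f_\ell,Gf_\ell)\to0$. We write $w_d$ for the value $G(0,0)$ on $\mathbb Z^d$.

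### 2.2 The $O(n)$ model and translation invariance

The spins $S_x$, $x\in\mathbb Z^d$, take values in $\mathbb S^{n-1}$ with the uniform a priori measure, and
$$H=-\sum_{x\sim x'}S_x\cdot S_{x'} .$$
Let $\langle\cdot\rangle_\Lambda^\xi$ be the Gibbs measure at inverse temperature $\beta$ in a finite set $\Lambda$, with boundary condition $\xi$. A *Gibbs state* is a probability measure $\mu$ with these conditional distributions.

We call $\mu$ *aperiodic* if there is no $N\ge1$ for which the function $(x,x')\mapsto\mu(S_x\cdot S_{x'})$ is invariant under translations by $N\mathbb Z^d$. An aperiodic state has infinitely many translates that are distinct even modulo $O(n)$. Its existence implies that some extremal Gibbs state is not translation invariant.

For $n=2$ write $S_x=(\cos\theta_x,\sin\theta_x)$. Let $\mu_\beta^+$ be the infinite volume limit with boundary condition $\theta=0$, and put
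$$m^*(\beta)=\mu^+_\beta(\cos\theta_0),\qquad\beta_c=\inf\{\beta:m^*(\beta)>0\}.$$
For $d\ge3$ one has $\beta_c<\infty$ [FSS76].

Almost surely no two neighboring spins are antipodal, so each oriented bond has an angle increment in $(-\pi,\pi)$. The *vorticity* of an oriented plaquette is the sum of its four increments divided by $2\pi$. It belongs to $\{-1,0,1\}$. For a plaquette $p$ of $\mathbb Z^2$ and $z\in\mathbb Z^{d-2}$, let $q(p,z)$ be the vorticity of $p\times\{z\}$. Let $p_0$ be the plaquette with vertices $\{0,1\}^2$.

### 2.3 A preparatory step: twisted slabs

Let $Y$ be a finite set, and let $E$ be a continuous function on the space $(\mathbb S^{n-1})^Y$ of *slices*. The *layered system* on $Y\times\mathbb Z^k$ has Hamiltonian
$$\sum_zE(S(\cdot,z))-\sum_{z\sim z'}\sum_{y\in Y}S(y,z)\cdot S(y,z').\tag{2.2}$$
Bonds in the second sum are called *parallel*. An *invariant state* is a Gibbs state of (2.2) invariant under $\mathbb Z^k$. Ergodic invariant states exist [Geo11, Chapter 14]. The $O(n)$ model itself is the case where $Y$ is a point, $E=0$ and $k=d$.

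Our second example is the *twisted slab*. Let $k=d-n$ and write $x=(y,z)\in\mathbb Z^n\times\mathbb Z^k$. Let $R_i$ be the reflection which changes the sign of the $i$-th spin component. For $W\ge10$ take $Y=\{0,\dots,W-1\}^n$, and extend each slice to $\mathbb Z^n$ by
$$s(y+We_i)=R_i\,s(y),\qquad i=1,\dots,n.\tag{2.3}$$
Put $E(s)=-\sum_{y\in Y}\sum_is(y)\cdot s(y+e_i)$. These bonds are called *transverse*. By (2.3), a state of the slab is also a measure on configurations in $\mathbb Z^d$.

**Lemma 1.** *The set of invariant states of a twisted slab is preserved by translations in $y$, and by applying $R_1$ to all spins. Every weak limit of such states as $W\to\infty$ is a Gibbs state of the $O(n)$ model, invariant under translations in $z$.*

*Proof.* The $R_i$ commute, and they preserve scalar products and the uniform measure. This gives the first claim. It also shows that the spins in any translate of $Y\times\mathbb Z^k$ may be used as coordinates.

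Let $\Lambda$ be finite and let $F$ be continuous and local. For large $W$, one such translate contains $\Lambda$, its neighbors and the support of $F$. In these coordinates the terms of (2.2) involving $\Lambda$ are those of $H$. So $F$ and $S\mapsto\langle F\rangle_\Lambda^S$ have the same expectation. Both functions are continuous and local, so this identity passes to the limit. ∎

### 2.4 Outline of main ideas

**1) Conditional expectation and harmonic extension.** In Section 3 we show that every invariant state of a layered system satisfies
$$\mu\big|(f,S(y,\cdot)-P_US(y,\cdot))\big|^2\le\frac n\beta(f,G_Uf).$$
The right side does not depend on $Y$ or $E$.

**2) Locating the defect.** If $k\ge3$ we let $U\uparrow\mathbb Z^k$. In an ergodic state, the averages of $S(y,\cdot)$ then converge to a deterministic vector $M(y)$, at a rate independent of $W$. The twist forces a singularity of $M$, which we move to the origin (Section 4). For the XY model and any $k\ge2$, a Peierls estimate locates a vortex sheet at low temperature (Section 5).

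**3) Excluding periodicity.** A periodic state in the ordered phase cannot contain such a defect (Sections 6 and 7).

#### Main results

**Theorem 2.** *Let $n=2$. There are constants $\beta_0(d)$ and $c(d)>0$ with the following property. Assume that either*

*(a) $d\ge5$ and $\beta>\beta_c$, or*

*(b) $d\ge4$ and $\beta\ge\beta_0(d)$.*

*Then there are a Gibbs state $\mu$ on $\mathbb Z^2\times\mathbb Z^{d-2}$, invariant under $\mathbb Z^{d-2}$, and a number $u$, such that the excess energy $D(b)=u-\mu(S_x\cdot S_{x'})$ of the bonds $b=\{x,x'\}$ satisfies*
$$D\ge0,\qquad D\not\equiv0,\qquad\lim_{N\to\infty}N^{-d}\sum_{b\subset[-N,N]^d}D(b)=0.\tag{2.4}$$
*In particular $\mu$ is aperiodic. In case (b) it can be chosen so that*
$$\mu\big(q(p_0,z)=1\big)\ge1-e^{-c\beta}\qquad\text{for all }z\in\mathbb Z^{d-2}.\tag{2.5}$$

**Theorem 3.** *Let $n\ge2$, $d\ge n+3$ and $\beta>nw_d$. Then the $O(n)$ model has an aperiodic Gibbs state, invariant under $\mathbb Z^{d-n}$.*

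**Remark 4.** The condition $\beta>nw_d$ is exactly the one under which [FSS76] gives long range order. We do not prove that the sheet in (2.5) is the only one in $\mu$. We also do not treat $d\le3$, intermediate temperatures for $d=4$, or $d\le n+2$ for $n\ge3$.

## 3 Conditional expectations and harmonic extensions

In this section we fix an arbitrary layered system.

### 3.1 Two bounds for the periodic state

Let $\nu_L$ be the Gibbs measure on $Y\times(\mathbb Z/L\mathbb Z)^k$, with $L$ even. Regard a slice as one spin in $\mathbb R^{n|Y|}$, with a priori measure $e^{-\beta E(s)}ds$. Then $\nu_L$ is a nearest neighbor ferromagnet, reflection positive in planes bisecting bonds. The following two results hold for any a priori measure.

*Gaussian domination* [FSS76]. For every $\mathbb R^n$-valued function $g$ on the parallel bonds,
$$\nu_L\Big(\exp\sum_bg_b\cdot\nabla_bS\Big)\le\exp\big(\|g\|^2/2\beta\big).\tag{3.1}$$

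*Chessboard estimate* [FILS78]. For measurable sets of slices $A_z$,
$$\nu_L\big(S(\cdot,z)\in A_z\text{ for all }z\big)\le\prod_z\nu_L\big(S(\cdot,z')\in A_z\text{ for all }z'\big)^{1/L^k}.\tag{3.2}$$

We also use an elementary fact. If a random vector $X\in\mathbb R^N$ satisfies $\mathbb Ee^{t\cdot X}\le e^{|t|^2/2}$ for all $t$, then
$$\mathbb Ee^{\lambda|X|^2/2}\le(1-\lambda)^{-N/2},\qquad0<\lambda<1.\tag{3.3}$$
To see this, integrate $t$ against the centered Gaussian measure of covariance $\lambda\,\mathrm{Id}$.

Let $\nu$ be a weak limit point of $\nu_L$. It is an invariant state. Convergence holds for all bounded measurable local functions, since their conditional expectations given the outside of a large box are continuous and local.

### 3.2 Conditional expectation

**Lemma 5.** *Let $F$ be bounded and local. Suppose there are $r\in\mathbb N$ and $a\in\mathbb R$ such that*
$$\nu\Big(\exp\sum_{z\in I}F\circ\tau_z\Big)\le e^{a|I|}$$
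*for every finite $I\subset r\mathbb Z^k$. Then $\mu(F)\le a$ for every invariant state $\mu$.*

*Proof.* Take $I=r\mathbb Z^k\cap[0,rN)^k$ and $\Phi=\sum_{z\in I}F\circ\tau_z$. This function depends on the spins in $Y\times Q$, for a cube $Q$ of side $rN+O(1)$. The number of bonds leaving $Y\times Q$ is $B=O(N^{k-1})$.

Changing the outside spins changes the conditional Hamiltonian by at most $2B$. So it changes the conditional expectation of $e^\Phi$ by a factor at most $e^{4\beta B}$. The states $\mu$ and $\nu$ have the same conditional expectations, and Jensen's inequality gives
$$N^k\mu(F)\le\log\mu(e^\Phi)\le4\beta B+\log\nu(e^\Phi)\le4\beta B+aN^k .$$
Divide by $N^k$ and let $N\to\infty$. ∎

The size of $Y$ enters only through $B$, and disappears in the limit.

### 3.3 Harmonic extension

Fix $y\in Y$, write $S_y=S(y,\cdot)$, and let $\zeta_U=S_y-P_US_y$.

**Proposition 6.** *For every invariant state $\mu$, every finite $U\subset\mathbb Z^k$ and every $f$,*
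$$\mu|(f,\zeta_U)|^2\le\frac n\beta(f,G_Uf).$$

*Proof.* By (2.1) and summation by parts,
$$(f,\zeta_U)=\sum_b\nabla_b(G_Uf)\,\nabla_bS_y .$$
Put $\sigma^2=(f,G_Uf)=\|\nabla G_Uf\|^2$. We may assume $\sigma>0$, and we set $X=\sqrt\beta\,\sigma^{-1}(f,\zeta_U)$.

For large $r$, the translates of $\sigma^{-1}\nabla G_Uf$ by $r\mathbb Z^k$ have disjoint supports, so they are orthonormal. By (3.1), for finite $I\subset r\mathbb Z^k$ the vector $(X\circ\tau_z)_{z\in I}\in\mathbb R^{n|I|}$ satisfies the hypothesis of (3.3) under $\nu$. Lemma 5 with $F=\lambda|X|^2/2$ now gives
$$\lambda\,\mu|X|^2\le-n\log(1-\lambda).$$
Divide by $\lambda$ and let $\lambda\downarrow0$. ∎

**Proposition 7.** *Let $k\ge3$ and let $\mu$ be an invariant state. There is a random vector $M(y)$ such that for every $f$,*
$$\mu\Big|\sum_zf(z)\big(S(y,z)-M(y)\big)\Big|^2\le\frac n\beta(f,Gf).\tag{3.4}$$
*If $\mu$ is ergodic, then $M(y)=\mu(S(y,0))$ almost surely.*

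*Proof.* Let $U_j=\{|z|_\infty\le2^j\}$ and $h_j=P_{U_j}S_y$, so that $|h_j|\le1$. Along a subsequence, $h_j(z)$ converges weakly in $L^2(\mu)$ for every $z$. The limit is almost surely a bounded harmonic function on $\mathbb Z^k$, hence constant in $z$. Call it $M(y)$.

Proposition 6 and weak lower semicontinuity of the norm give (3.4). Taking $f=f_\ell$ shows that $M(y)$ is the $L^2$ limit of $(f_\ell,S_y)$. The last claim follows from the ergodic theorem. ∎

## 4 Defects of dimension at least three

Let $k=d-n\ge3$. A *defect state* is a Gibbs state $\mu$ of the $O(n)$ model, invariant under translations in $z$, such that the deterministic vectors $M(y)=\mu(S(y,0))$ satisfy (3.4) for all $y\in\mathbb Z^n$ and all $f$, and
$$0\in\operatorname{conv}\{M(y):y\in\{0,1\}^n\}.\tag{4.1}$$
In a defect state, (3.4) implies
$$(f_\ell,S_y)\to M(y)\quad\text{in }L^2(\mu).\tag{4.2}$$

**Proposition 8.** *Defect states exist for every $\beta>0$. A weak limit of defect states at $\beta_j\to\beta$ is a defect state at $\beta$.*

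*Proof.* Take an ergodic invariant state of the twisted slab of width $W$. By Proposition 7 its magnetization $M$ satisfies (3.4). Moreover $M(y+We_i)=R_iM(y)$. By Lemma 14 in the appendix, there is a unit cube such that $0$ lies in the convex hull of the values of $M$ at its vertices. By Lemma 1 we may translate this cube to $\{0,1\}^n$.

Conditions (3.4) and (4.1) are preserved by weak limits, and their constants do not depend on $W$. So any limit point as $W\to\infty$ is a defect state. The second claim follows in the same way, since $\langle\cdot\rangle_\Lambda^\xi$ is continuous in $\beta$, uniformly in $\xi$. ∎

At high temperature $M\equiv0$ and the proposition has no content. Long range order is used in Section 7.

## 5 Pinning of a vortex sheet

In this section $n=2$ and $k=d-2\ge2$, and we work in a twisted slab. We identify its cross-section with $(\mathbb Z/W\mathbb Z)^2$. Constants depend only on $d$.

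Call a transverse bond $\{x,x'\}$ *bad* if $|S_x+S_{x'}|\le\frac1{10}$. Call a parallel bond *bad* if $|S_x-S_{x'}|\ge\frac1{20}$. These quantities are computed in the extension (2.3), and do not depend on the lift of the bond.

### 5.1 The energy barrier

A vortex can move continuously to a neighboring plaquette only by making two neighboring spins antipodal. The resulting barrier is known numerically from Josephson arrays [LAT83]. We need a bound which holds whatever the surrounding spins are.

**Lemma 9.** *For each transverse bond $b$ there are maps $T_\pm$ of the space of slices, which rotate each spin within distance $1$ of $b$ by a fixed site-dependent angle and leave the other spins unchanged, such that*
$$E(T_+s)+E(T_-s)\le2E(s)-\tfrac1{400}$$
*whenever $b$ is bad in $s$.*

*Proof.* We may take $b=\{(0,0),(1,0)\}$. Prescribe
$$\chi(0,0)=3,\qquad\chi(0,\pm1)=1,\qquad\chi(1,\pm1)=-1,\qquad\chi(1,0)=-3.$$
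Extend $\chi$ harmonically to the two sites $(-1,0)$ and $(2,0)$, with $\chi=0$ everywhere else. Thus $\chi(-1,0)=\frac34=-\chi(2,0)$. Let $T_\pm$ replace $\theta$ by $\theta\pm t\chi$ near $b$, with $t=\frac1{20}$, and extend the result by (2.3).

We have $(\nabla\chi)^2=36$ on $b$, and $(\nabla\chi)^2=4$ on each of the six other bonds of the two plaquettes containing $b$. On the remaining bonds the sum of $(\nabla\chi)^2$ is $8+2\cdot\frac{27}4=\frac{43}2$. Also $\sum(\nabla\chi)^4\le1500$.

Let $s_0,s_1,s_2,s_3$ be the consecutive spins around one of the two plaquettes, with $s_0,s_3$ at the ends of $b$. Since $b$ is bad, $s_0\cdot s_3\le-1+\frac1{200}$. Furthermore,
$$s_0\cdot s_1+s_1\cdot s_2+s_2\cdot s_3=\tfrac32-\tfrac12|s_0-s_1+s_2|^2+s_2\cdot(s_0+s_3)\le\tfrac85.$$
Therefore
$$\sum\cos(\nabla\theta)(\nabla\chi)^2\le36\big(-1+\tfrac1{200}\big)+8\cdot\tfrac85+\tfrac{43}2\le-\tfrac32 .$$
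Using $|2(1-\cos a)-a^2|\le a^4/12$, we obtain
$$E(T_+s)+E(T_-s)-2E(s)=2\sum\cos(\nabla\theta)\big(1-\cos(t\nabla\chi)\big)\le-\tfrac32t^2+125t^4\le-\tfrac1{400}.\qquad∎$$

### 5.2 Bad bonds

**Lemma 10.** *There is $c>0$ such that for large $\beta$, every $W\ge10$, every invariant state $\mu$ of the slab and every finite set $\Gamma$ of its bonds,*
$$\mu(\text{all bonds of }\Gamma\text{ are bad})\le e^{-c\beta|\Gamma|}.$$

*Proof.* We first consider $\nu_L$. By (3.1) and (3.3) with $\lambda=\frac12$, any $N$ given parallel bonds are all bad with probability at most $(2e^{-\beta/1600})^N$.

Next take $N$ bonds of the cross-section at mutual distance at least $10$, and let $A$ be the set of slices in which they are all bad. Let $\mathcal T_\pm$ apply the corresponding $N$ maps $T_\pm$ in every slice. These transformations preserve the uniform measure. They also preserve the energy of each parallel bond, because its two spins are rotated by the same angle.

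No transverse bond is affected by two of the $N$ maps, so the gains in Lemma 9 add up. Let $H_L$ be the Hamiltonian of $\nu_L$. On the event that all slices lie in $A$,
$$e^{-\beta H_L(S)}\le e^{-\beta NL^k/800}\cdot\tfrac12\big(e^{-\beta H_L(\mathcal T_+S)}+e^{-\beta H_L(\mathcal T_-S)}\big).$$
Integrating, this event has probability at most $e^{-\beta NL^k/800}$. By (3.2), a set $\Gamma'$ of transverse bonds which is $10$-separated within each slice is entirely bad with probability at most $e^{-\beta|\Gamma'|/800}$.

Either half of the bonds of $\Gamma$ are parallel, or $\Gamma$ contains such a set $\Gamma'$ with $|\Gamma'|\ge c_1|\Gamma|$, for an absolute constant $c_1>0$. This proves the lemma for $\nu$.

For general $\mu$, let $X$ be the indicator that all bonds of $\Gamma$ are bad, and let $\rho=e^{-c\beta|\Gamma|}$. Choose $r$ so that the translates of $\Gamma$ by $r\mathbb Z^k$ are disjoint. For finite $I\subset r\mathbb Z^k$ and $\lambda>0$, expanding the product gives
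$$\nu\Big(\prod_{z\in I}\big(1+(e^\lambda-1)X\circ\tau_z\big)\Big)\le\big(1+(e^\lambda-1)\rho\big)^{|I|}.$$
Lemma 5 with $F=\lambda X$ yields $\lambda\mu(X)\le(e^\lambda-1)\rho$. Divide by $\lambda$ and let $\lambda\downarrow0$. ∎

### 5.3 The sheet

**Proposition 11.** *Let $n=2$ and $d\ge4$. For large $\beta$ there is a Gibbs state on $\mathbb Z^d$, invariant under translations in $z$, which satisfies (2.5).*

*Proof.* Let $\mu$ be an ergodic invariant state of the slab. We represent the plaquettes $p$ of the cross-section by those in $[0,W]^2$.

*Clusters.* Call a pair $(p,z)$ a *cell*. It is *bad* if a vertex of $p\times\{z\}$ belongs to a bad bond. A cell touches at most $8d$ bonds, and a bond touches at most $8$ cells. By Lemma 10, any $N$ given cells are all bad with probability at most $\varepsilon^N$, where $\varepsilon=8d\,e^{-c\beta/8}$.

Two cells are adjacent if their $\ell^\infty$ distance in $(\mathbb Z/W\mathbb Z)^2\times\mathbb Z^k$ is $1$. A *cluster* is a connected component of bad cells. If $3^d\varepsilon<1$, counting paths shows that almost surely all clusters are finite. Let $Q_C\subset\mathbb Z^k$ be the smallest rectangular box containing the projection of a cluster $C$. Say that $C$ *covers* $(p,z)$ if $C$ meets $\{p\}\times\mathbb Z^k$ and $z\in Q_C$.

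Suppose that $C$ covers $(p,z)$ and contains $(p,z')$, with $|z-z'|_\infty=r$. Then a self-avoiding path of $r+1$ bad cells starts at $(p,z')$. So for large $\beta$, the expected number of clusters covering a given cell is at most
$$\sum_{r\ge0}(2r+1)^k3^{dr}\varepsilon^{r+1}\le2\varepsilon.\tag{5.1}$$

*Changes of vorticity.* Fix $z\sim z'$. For a bond $b$ of the cross-section, let $v(b)$ be the vorticity of the plaquette $b\times\{z,z'\}$. It is well defined up to sign.

Suppose that $b\times\{z\}$ and the two parallel bonds of this plaquette are not bad. Slide the two spins at $z'$ along the shorter arcs to the corresponding spins at $z$. No bond of the plaquette becomes antipodal on the way, and the final vorticity is zero, so $v(b)=0$. The same holds with $z$ and $z'$ exchanged. Hence
$$v(b)\ne0\ \Longrightarrow\ (p,z)\text{ and }(p,z')\text{ are bad for both plaquettes }p\supset b.\tag{5.2}$$
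The oriented vorticities of the six faces of a cube add up to zero. Thus
$$J(p;z,z'):=q(p,z')-q(p,z)=\sum_{b\subset p}\pm v(b).\tag{5.3}$$
In particular $J(p;z,z')\ne0$ only if $(p,z)$ and $(p,z')$ belong to one cluster.

Put $J_C(p;z,z')=J(p;z,z')\mathbf 1_{(p,z)\in C}$, so that $J=\sum_CJ_C$. By (5.2), if $v(b)\ne0$ then $C$ contains both or neither of the two cells $(p,z)$ with $p\supset b$. So (5.3) gives
$$\sum_pJ_C(p;z,z')\equiv0\pmod2.\tag{5.4}$$

*Removing the clusters.* Fix $p$. The bad cells above the four corners of an elementary square of $\mathbb Z^k$ belong to one cluster. On this square $J_C(p;\cdot)$ therefore equals either $J(p;\cdot)$ or $0$, and in both cases its circulation vanishes. Hence $J_C(p;\cdot)$ is the gradient of an integer valued function $a_C(p,\cdot)$ on $\mathbb Z^k$.

Since $k\ge2$, the complement of $Q_C$ is connected, and we may take $a_C(p,\cdot)=0$ there. Then $a_C(p,z)=0$ unless $C$ covers $(p,z)$. By (5.4), $\sum_pa_C(p,z)$ is even for every $z$. Define
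$$\bar q(p)=q(p,z)-\sum_Ca_C(p,z).$$
By (5.1) the sum is almost surely finite. The right side does not depend on $z$, so by ergodicity $\bar q(p)$ is deterministic. Again by (5.1),
$$\mu\big(q(p,z)=\bar q(p)\big)\ge1-2\varepsilon.$$

By Lemma 15, $\sum_pq(p,z)$ is odd. Hence $\sum_p\bar q(p)$ is odd, and $\bar q(p)=\pm1$ for some $p$. By Lemma 1 we may translate and reflect so that $\mu(q(p_0,z)=1)\ge1-2\varepsilon$.

Finally let $W\to\infty$ along a subsequence. The bound passes to the limit, because the discontinuities of $q(p_0,z)$ form a null set for every Gibbs state. ∎

## 6 The energy profile

In this section $n=2$. We use two standard facts.

First, by the Ginibre and Griffiths inequalities [Gin70, MMP78], $\mu_\beta^+$ exists and is invariant under the symmetries of the lattice. The function $g_\beta(x)=\mu_\beta^+(S_0\cdot S_x)$ and the magnetization $m^*(\beta)$ are nondecreasing in $\beta$, and $g_\beta(x)\ge m^*(\beta)^2$.

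Second, for every translation invariant Gibbs state $\mu$ at $\beta$, the number $\sum_i\mu(S_0\cdot S_{e_i})$ is a subgradient at $\beta$ of the pressure, which is convex [Geo11, Chapter 16].

**Lemma 12.** *Let $\mu$ be any Gibbs state at $\beta$. For $x'\sim x''$ the number $D=g_\beta(e_1)-\mu(S_{x'}\cdot S_{x''})$ is nonnegative, and for every $x$,*
$$\big|g_\beta(x''-x)\,\mu(S_x\cdot S_{x'})-g_\beta(x'-x)\,\mu(S_x\cdot S_{x''})\big|\le\sqrt{2D}.\tag{6.1}$$

*Proof.* Let $\theta,\theta'$ be independent, with laws $\langle\cdot\rangle^0_\Lambda$ and $\langle\cdot\rangle_\Lambda^\xi$. Substitute $\theta=\alpha-\gamma$ and $\theta'=\alpha+\gamma$, with $\alpha=\gamma=\xi/2$ outside $\Lambda$. Inside $\Lambda$ this is a surjective homomorphism of tori, so it preserves Haar measure. The joint weight becomes
$$\exp\Big(2\beta\sum_b\cos\nabla_b\alpha\,\cos\nabla_b\gamma\Big).$$
Expanding the exponential shows that the symmetric form $\mathcal B(F,F')=\mathbb E[F(\alpha)F'(\gamma)]$ is positive semidefinite.

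For $m,l\in\mathbb Z^\Lambda$ we have the identity
$$\cos\big((m+l)\cdot\theta-l\cdot\theta'\big)-\cos\big((m+l)\cdot\theta'-l\cdot\theta\big)=2\sin(m\cdot\alpha)\sin\big((m+2l)\cdot\gamma\big).$$
Write $C^\xi(m)=\langle\cos(m\cdot\theta)\rangle_\Lambda^\xi$ and $F_m(\alpha)=\sin(m\cdot\alpha)$. Since the law of $\theta$ is even, taking expectations gives
$$C^0(m+l)C^\xi(l)-C^0(l)C^\xi(m+l)=2\mathcal B(F_m,F_{m+2l}).$$
The case $l=0$ shows that $2\mathcal B(F_m,F_m)=C^0(m)-C^\xi(m)\in[0,2]$ for every $m$. By the Cauchy–Schwarz inequality,
$$\big|C^0(m+l)C^\xi(l)-C^0(l)C^\xi(m+l)\big|\le\sqrt{2\big(C^0(m)-C^\xi(m)\big)}.$$
Take $l=\delta_{x'}-\delta_x$ and $m=\delta_{x''}-\delta_{x'}$. Average over $\xi$ with law $\mu$, use concavity of the square root, and let $\Lambda\uparrow\mathbb Z^d$. ∎

By approaching $\beta$ from below we avoid any assumption on differentiability of the pressure.

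**Proposition 13.** *Let $\beta_c<\beta_j<\beta$ with $\beta_j\uparrow\beta$, and let $\mu$ be a weak limit of Gibbs states at $\beta_j$. Put $g=\lim_jg_{\beta_j}$ and $u=g(e_1)$, and define $D(b)$ as in Theorem 2. Then $D\ge0$ and the limit in (2.4) is zero. If $D\equiv0$, then*
$$\mu(S_x\cdot S_{x'})\ge m^*(\beta_1)^2>0\qquad\text{for all }x,x'.\tag{6.2}$$

*Proof.* Passing to the limit in Lemma 12 gives $D\ge0$, and (6.1) with $g$ in place of $g_\beta$.

Let $\bar\mu$ be any limit point of the averages of the translates of $\mu$ over $[-N,N]^d$. It is a translation invariant Gibbs state at $\beta$. Subgradients of a convex function are monotone, so
$$\sum_i\bar\mu(S_0\cdot S_{e_i})\ge d\,g_{\beta_j}(e_1)\qquad\text{for every }j.$$
Thus every limit point of the averages of $D$ is at most $0$. Since $D\ge0$, the averages tend to $0$.

If $D\equiv0$, then (6.1) shows that $\mu(S_x\cdot S_{x'})/g(x'-x)$ does not depend on $x'$. It equals $1$ at $x'=x$. Since $g\ge m^*(\beta_1)^2$, this proves (6.2). ∎

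## 7 Proof of translation symmetry breaking

*Proof of Theorem 2.* (a) Choose $\beta_j\uparrow\beta$ with $\beta_c<\beta_j<\beta$, and a defect state at each $\beta_j$. Let $\mu$ be a weak limit point. By Proposition 8 it is a defect state. By Proposition 13, it remains to show that $D\not\equiv0$.

If $D\equiv0$, then (6.2) and (4.2) give
$$M(y)\cdot M(y')=\lim_{\ell\to\infty}\mu\big((f_\ell,S_y)\cdot(f_\ell,S_{y'})\big)\ge m^*(\beta_1)^2>0$$
for all $y,y'$. No convex combination of the vectors $M(y)$ can then vanish, which contradicts (4.1).

(b) Take $\beta_0>\beta_c$ large. Let $\mu$ be a weak limit point of the states of Proposition 11 at a strictly increasing sequence $\beta_j\uparrow\beta$. It satisfies (2.5), and Proposition 13 applies.

Use (3.4) for $\mu^+_{\beta_j}$, with $Y$ a point, $k=d$ and $f=\delta_0-\delta_{e_1}$. Since $(f,Gf)=1/d$, this gives $u\ge1-1/(d\beta)$.

A plaquette of vorticity $1$ has an increment of at least $\pi/2$, so the sum of its four scalar products is at most $3$. Hence, for large $\beta$,
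$$\sum_{b\subset p_0\times\{0\}}D(b)\ge4-\frac4{d\beta}-3-e^{-c\beta}>0 .$$

In both cases (2.4) holds. A periodic nonnegative function with mean zero vanishes identically, so $\mu$ is aperiodic. ∎

*Proof of Theorem 3.* Let $\mu$ be a defect state, and suppose that its two-point function is invariant under $N\mathbb Z^d$. Let $\bar\mu$ be a limit point of the averages of its translates over large cubes. Then for every $f$ on $\mathbb Z^d$ and every cube $K\subset\mathbb Z^n$ of side $N$,
$$\bar\mu|(f,S)|^2=N^{-n}\sum_{y\in K}\mu\Big|\sum_xf(x)S_{x+(y,0)}\Big|^2.\tag{7.1}$$
The state $\bar\mu$ is a translation invariant Gibbs state. Proposition 7, with $Y$ a point and $k=d$, gives a random vector $\bar M$ such that
$$\bar\mu\Big|\sum_xf(x)(S_x-\bar M)\Big|^2\le\frac n\beta(f,Gf),\tag{7.2}$$
where $G$ is now the Green's function of $\mathbb Z^d$.

First take $f(y,z)=(\delta_{e_i}-\delta_0)(y)f_\ell(z)$. Then $\sum f=0$, and (2.1) gives $(f,Gf)\le\|f_\ell\|^2\to0$. By (7.1), (7.2) and (4.2),
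$$\sum_{y\in K}|M(y+e_i)-M(y)|^2=0.$$
Since $K$ and $i$ are arbitrary, $M$ is constant. By (4.1), $M\equiv0$.

Next take $f(y,z)=\delta_0(y)f_\ell(z)$. By (7.1) and (4.2), $(f,S)\to0$ in $L^2(\bar\mu)$. Since $(f,Gf)\to0$, (7.2) shows that $(f,S)\to\bar M$. Hence $\bar M=0$.

Finally, $f=\delta_0$ in (7.2) gives $1\le nw_d/\beta$, contrary to the hypothesis. ∎

## Appendix A. Topological consequences of the twist

**Lemma 14.** *Let $M:\mathbb Z^n\to\mathbb R^n$ satisfy $M(y+We_i)=R_iM(y)$ for all $y$ and $i$. Then $0$ lies in the convex hull of the values of $M$ at the vertices of some unit cube.*

*Proof.* Extend $M$ to $\mathbb R^n$ by multilinear interpolation. It suffices to show that the extension has a zero. The extension obeys the same rule as $M$, so it is a continuous section of a vector bundle of rank $n$ over the torus $\mathbb R^n/W\mathbb Z^n$.

The smooth section $y\mapsto(\sin(\pi y_i/W))_{i\le n}$ of this bundle has exactly one zero, which is nondegenerate. For smooth sections with only nondegenerate zeros, the parity of the number of zeros depends only on the bundle [Hir76, Chapter 5]. If $M$ had no zero, a smooth approximation would have none either, which is impossible. ∎

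**Lemma 15.** *Let $n=2$, and let $s$ satisfy (2.3) and have no antipodal neighbors. Then the total vorticity of the plaquettes in $[0,W]^2$ is odd.*

*Proof.* Let $a_i$ be the sum of the angle increments along the segment from $0$ to $We_i$. Reflections reverse increments, so the sum along the opposite side of the square, in the same direction, is $-a_i$. The total vorticity is therefore $(a_1-a_2)/\pi$.

By (2.3), $a_1\equiv\pi-2\theta(0)$ and $a_2\equiv-2\theta(0)$ modulo $2\pi$. Hence $a_1-a_2\equiv\pi$ modulo $2\pi$. ∎
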